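\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The limiting density and the operator norm\\ of the large sieve matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the matrix of the large sieve inequality for sums of length $N$ and Farey fractions of order $Q$, when $N\sim\alpha Q^2$. We prove that its limiting eigenvalue distribution is absolutely continuous, apart from the atom at zero that is forced by the rank. This answers a question of Boca and Radziwi\l\l. We also prove that the largest eigenvalue, which is the optimal constant in the inequality, converges after normalization to the right edge of that distribution. Finally, we sharpen the inequality itself. For an absolute constant $c>0$, the classical factor $N+Q^2-1$ can be replaced by $Q^2$ whenever $N\le cQ^2$. For $N\sim\alpha Q^2$ this is asymptotically best possible, also in the large sieve for Dirichlet characters.
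\end{abstract}

\section{Introduction}

The large sieve is one of the basic inequalities of analytic number theory. Let $\F_Q$ be the set of reduced fractions in $(0,1]$ with denominator at most $Q$, and let $e(x)=e^{2\pi ix}$. In the form reached by Montgomery and Vaughan \cite{MV73} and by Selberg (see the survey \cite{Mont}), the inequality says that
\begin{equation}\label{LS}
\sum_{\theta\in\F_Q}\Big|\sum_{n=1}^N w_ne(n\theta)\Big|^2\le (N+Q^2-1)\sum_{n=1}^N|w_n|^2
\end{equation}
for all $w\in\C^N$. This is a bound for the largest eigenvalue of $A^*A$, where
\[
A=A_{N,Q}:=\big(e(n\theta)\big)_{\theta\in\F_Q,\ 1\le n\le N}.
\]
Its proof uses only that the points of $\F_Q$ are $\delta$-spaced modulo $1$, with $\delta=Q^{-2}$. For general $\delta$-spaced points and small $N\delta$, Bombieri and Davenport \cite{BD} obtained the better factor $\delta^{-1}(1+O(N^3\delta^3))$ and showed that the error term cannot be removed.

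Ramar\'e \cite{Ra1} studied the whole spectrum of $A^*A$ in the critical range $N\asymp Q^2$. He computed the second moment of the eigenvalues and conjectured that they have a limiting distribution. In \cite{Ra2} he considered the square case $N=|\F_Q|$ and improved the upper bound for the largest eigenvalue there. His computations suggested that the limiting distribution is \emph{not} absolutely continuous. Boca and Radziwi\l\l\ \cite{BR} then proved that a limit $\mu_\alpha$ exists whenever $N\sim\alpha Q^2$, and they expressed its moments as series of integrals. They asked whether $\mu_\alpha$ is absolutely continuous except for a possible atom at $0$, and they left the finer properties of $\mu_\alpha$ as an open problem.

In this paper we answer their question affirmatively and we find the mass of the atom. In the square case the mass is zero, so the limit is absolutely continuous, contrary to what the numerical evidence suggested. We then show that there are no outliers, so that the optimal constant in \eqref{LS} is governed by the edge of $\mu_\alpha$. We compute this edge when $\alpha$ is small, and when $\alpha$ is equal to or slightly larger than an integer. For small $\alpha$ the resulting inequality is false for general $\delta$-spaced points, so its proof has to use the structure of the Farey sequence.

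\smallskip

\noindent\textbf{Notation}. Throughout, $N$ and $Q$ are positive integers and $\rho:=3/\pi^2$, so that $|\F_Q|\sim\rho Q^2$. We write $|\cdot|_{\op}$ for the operator norm and $\|x\|$ for the distance from $x$ to $\Z$. If $\lambda_1,\dots,\lambda_N$ are the eigenvalues of $A^*A$, we let
\[
\mu_{N,Q}:=\frac1N\sum_{i=1}^N\delta_{\lambda_i/N},\qquad \Delta(N,Q):=\max_i\lambda_i=|A|_{\op}^2 .
\]
Thus $\Delta(N,Q)$ is the optimal constant in \eqref{LS}. It is non-decreasing in each variable. The Fourier transform is $\hat f(\xi)=\int f(z)e(-z\xi)\,dz$. A subset of $\R$ is called \emph{separated} if its points are at distance at least $1$ from each other.

\section{Statement of the results}

We use the following theorem of Boca and Radziwi\l\l\ \cite[Corollary 1]{BR}. For each $\alpha>0$ there is a probability measure $\mu_\alpha$ on $[0,\infty)$ such that
\begin{equation}\label{weak}
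\mu_{N,Q}\Rightarrow\mu_\alpha\qquad\text{as } Q\to\infty \text{ with } N\sim\alpha Q^2 .
\end{equation}
By \eqref{LS}, the support of $\mu_\alpha$ is contained in $[0,1+1/\alpha]$. Our first result describes the type of this measure.

\begin{thm}\label{thmDensity}
For every $\alpha>0$,
\[
\mu_\alpha=\Big(1-\frac{\rho}{\alpha}\Big)_+\delta_0+f_\alpha(t)\,dt,
\]
where $0\le f_\alpha(t)\le(1+\rho/\alpha)/t$ for $t>0$. In particular, $\mu_\alpha$ is absolutely continuous if and only if $\alpha\le 3/\pi^2$.
\end{thm}

Weak convergence gives only a lower bound for the largest eigenvalue. The next theorem gives the matching upper bound, which holds for every finite $N$ and $Q$. Let
\begin{equation}\label{Fdef}
F(\alpha):=\alpha\cdot\max\supp\mu_\alpha .
\end{equation}

\begin{thm}\label{thmEdge}
Let $\alpha>0$.
\begin{itemize}
\item[(a)] If $\alpha Q^2-1<N\le\alpha Q^2+1$, then every non-zero eigenvalue of $A^*A/(\alpha Q^2)$ belongs to $\supp\mu_\alpha$. Consequently,
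\begin{equation}\label{finiteBound}
\Delta(N,Q)\le F(\alpha)Q^2\qquad\text{whenever } N\le\alpha Q^2+1 .
\end{equation}
\item[(b)] If $Q\to\infty$ and $N\sim\alpha Q^2$, then $\Delta(N,Q)/Q^2\to F(\alpha)$.
\item[(c)] $F(\alpha)$ is non-decreasing and $F(\alpha)/\alpha$ is non-increasing, so $F$ is continuous. Moreover,
\begin{equation}\label{Fbounds}
\max\Big\{\lfloor\alpha\rfloor+1,\ \alpha+\frac{\alpha}{\lceil\alpha\rceil}\Big\}\le F(\alpha)\le\alpha+1 .
\end{equation}
\item[(d)] If $\alpha$ is not an integer, then $\supp\mu_\alpha$ contains $[\lfloor\alpha\rfloor/\alpha,\lceil\alpha\rceil/\alpha]$.
\end{itemize}
\end{thm}

The two sides of \eqref{Fbounds} agree when $\alpha$ is an integer, so \eqref{LS} is asymptotically sharp there. Just to the right of each integer, it is the lower bound that gives the true value.

\begin{thm}\label{thmSharp}
For every integer $k\ge0$ there is $c_k\in(0,1)$ such that
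\begin{equation}\label{sharpLS}
\sum_{\theta\in\F_Q}\Big|\sum_{n=1}^N w_ne(n\theta)\Big|^2\le (k+1)Q^2\sum_{n=1}^N|w_n|^2
\end{equation}
for all $N,Q$ with $N\le(k+c_k)Q^2+1$ and all $w\in\C^N$. Hence $F(\alpha)=k+1$ for all positive $\alpha\in[k,k+c_k]$, and $\supp\mu_\alpha=[0,1/\alpha]$ for $0<\alpha\le c_0$.
\end{thm}

The same constants are optimal for Dirichlet characters. Let $\Delta^\times(N,Q)$ be the least number such that, for all $w\in\C^N$,
\begin{equation}\label{multLS}
\sum_{q\le Q}\frac{q}{\varphi(q)}\sum_{\substack{\chi\bmod q\\ \text{primitive}}}\Big|\sum_{n=1}^Nw_n\chi(n)\Big|^2\le\Delta^\times(N,Q)\sum_{n=1}^N|w_n|^2 .
\end{equation}

\begin{cor}\label{corMult}
Let $k\ge0$ be an integer. Suppose that $Q\to\infty$, $N/Q\to\infty$ and $N/Q^2\to\alpha\in[k,k+c_k]$. Then
\[
\Delta^\times(N,Q)\sim\Delta(N,Q)\sim(k+1)Q^2 .
\]
\end{cor}

\begin{rem}
We do not obtain a closed formula for $F$ on all of $(0,\infty)$. By \eqref{Fbounds}, necessarily $c_k\le1/(k+2)$. If \eqref{sharpLS} held with $c_k=1/(k+2)$ for all $k$, then $F$ would be equal to the left side of \eqref{Fbounds}. Our proof gives much smaller constants. In particular, we do not prove that one can take $c_0\ge3/\pi^2$.
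\end{rem}

\section{Analysis of the sine kernel on separated sets}

For a finite set $\Theta\subset(0,1]$ and an integer $n\ge0$, let $B_n(\Theta)$ be the matrix indexed by $\Theta$ with entries
\begin{equation}\label{Dirichlet}
\sum_{j=1}^ne(j(\theta-\theta'))=e\big(\tfrac{n+1}{2}(\theta-\theta')\big)D_n(\theta-\theta'),\qquad D_n(x):=\frac{\sin\pi nx}{\sin\pi x}.
\end{equation}
Then $B_N(\F_Q)=AA^*$ has the same non-zero eigenvalues as $A^*A$. If $N\sim\alpha Q^2$, then, locally uniformly in $z$,
\begin{equation}\label{kernelLimit}
Q^{-2}D_N(z/Q^2)\to\kappa_\alpha(z):=\frac{\sin\pi\alpha z}{\pi z}.
\end{equation}
For a separated set $S$ we therefore consider the matrix $G_\alpha(S):=(\kappa_\alpha(s-s'))_{s,s'\in S}$. For finitely supported $u$,
\begin{equation}\label{form}
\langle G_\alpha(S)u,u\rangle=\int_{-\alpha/2}^{\alpha/2}\Big|\sum_{s\in S}u(s)e(s\xi)\Big|^2d\xi .
\end{equation}
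Thus $G_\alpha(S)$ is non-negative and increases with $\alpha$. It is bounded on $\ell^2(S)$ by the next lemma, which is what Montgomery and Vaughan's proof of Hilbert's inequality \cite{MV74} yields.

\begin{lem}\label{lemMV}
Let $S$ be separated and let $V_S(s):=\sum_{s'\in S\setminus\{s\}}(s-s')^{-2}$. Then
\[
|G_\alpha(S)|_{\op}\le\alpha+\frac1\pi\Big(3\sup_{s\in S}V_S(s)\Big)^{1/2}\le\alpha+1 .
\]
\end{lem}

\begin{proof}
We may assume that $S$ is finite. Let $H$ and $H_2$ have zero diagonal and off-diagonal entries $(s-s')^{-1}$ and $(s-s')^{-2}$ respectively. With $E:=\diag(e(\alpha s/2))$ we have
\[
G_\alpha(S)=\alpha I+\frac1{2\pi i}(EHE^*-E^*HE),
\]
so $|G_\alpha(S)|_{\op}\le\alpha+|H|_{\op}/\pi$. Partial fractions give
\[
H^*H=\diag(V_S)+2H_2+bH-Hb,\qquad b:=\diag\Big(\sum_{r\in S\setminus\{s\}}\frac1{r-s}\Big).
\]
Since $H$ is skew-Hermitian, it has a unit eigenvector $u$ with $\|Hu\|_2=|H|_{\op}$, and $\langle(bH-Hb)u,u\rangle=0$ for this vector. The row sums of $H_2$ are the numbers $V_S(s)$. Hence $|H|_{\op}^2\le3\max V_S$. Finally, $V_S\le\pi^2/3$.
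\end{proof}

For periodic sets, the spectrum of $G_\alpha$ is computed from the finite matrices.

\begin{lem}\label{lemFloquet}
Let $\Theta\subset(0,1]$ be finite and let $\ell>0$ be such that $S=\ell(\Theta+\Z)$ is separated. Then
\[
\spec G_\alpha(S)=\bigcup_{n\in\Z:\ |n-\alpha\ell|<1}\ell^{-1}\spec B_n(\Theta).
\]
\end{lem}

\begin{proof}
For finitely supported $u$, let $U_\theta(y):=\sum_{j\in\Z}u(\ell(\theta+j))\,e((\theta+j)y)$. Put $I:=[-\alpha\ell/2-1,-\alpha\ell/2)$. The map $u\mapsto(U_\theta)_{\theta\in\Theta}$ extends to a unitary map from $\ell^2(S)$ onto $L^2(I;\C^\Theta)$. Also $U_\theta(y+j)=e(j\theta)U_\theta(y)$ for $j\in\Z$. By \eqref{form},
\[
\langle G_\alpha(S)u,u\rangle=\frac1\ell\int_{-\alpha\ell/2}^{\alpha\ell/2}\Big|\sum_\theta U_\theta(y)\Big|^2dy
=\frac1\ell\int_I\sum_{j=1}^{n(y)}\Big|\sum_\theta e(j\theta)U_\theta(y)\Big|^2dy,
\]
where $n(y):=\lfloor\alpha\ell/2-y\rfloor$. So $G_\alpha(S)$ is unitarily equivalent to multiplication by the transpose of $\ell^{-1}B_{n(y)}(\Theta)$. The values that $n(y)$ takes on sets of positive measure are exactly the integers $n$ with $|n-\alpha\ell|<1$.
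\end{proof}

For lower bounds we use the interpolation theorem of Beurling and Kahane (see \cite{Kah} and \cite{OU}). It says that if $S$ is separated and
\[
\limsup_{r\to\infty}\ \sup_{x\in\R}\frac{|S\cap[x,x+r]|}{r}<\alpha,
\]
then $G_\alpha(S)\ge\delta I$ for some $\delta>0$. We need $\delta$ to be uniform in $S$.

\begin{lem}\label{lemBeurling}
Let $0<\beta<\alpha$ and $C>0$. There is $\delta>0$ such that $G_\alpha(S)\ge\delta I$ for every separated $S$ that satisfies
\begin{equation}\label{sparse}
|S\cap[x,x+r]|\le\beta r+C\qquad\text{for all } x\in\R,\ r\ge0 .
\end{equation}
\end{lem}

\begin{proof}
If not, there are finite separated sets $S_1,S_2,\dots$ satisfying \eqref{sparse} such that the least eigenvalue of $G_\alpha(S_i)$ tends to $0$. Translate them so that $\min S_{i+1}\ge\max S_i+1+C/\beta$. Their union is separated and satisfies \eqref{sparse}. This contradicts the theorem just quoted.
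\end{proof}

\section{Proof of Theorem \ref{thmDensity}}

The theorem follows from the two statements
\begin{align}
\mu_\alpha((u,v])&\le\Big(1+\frac\rho\alpha\Big)\frac{v-u}{u}\qquad\text{for all } 0<u<v,\label{Lipschitz}\\
\mu_\alpha((0,\infty))&=\min\{1,\rho/\alpha\}.\label{mass}
\end{align}
Indeed, \eqref{Lipschitz} shows that the distribution function of $\mu_\alpha$ is locally Lipschitz on $(0,\infty)$, with the stated bound on its derivative. In this section $N:=\lfloor\alpha Q^2\rfloor$.

\medskip

\noindent\textsc{Proof of \eqref{Lipschitz}.} We compare $A$ with a slightly larger matrix of the same shape. By \eqref{weak}, the enlargement dilates the spectrum, and yet it is a perturbation of small rank. (In a different setting, a monotone motion of eigenvalues is played against finite rank perturbations in \cite{JK}.)

By right continuity we may assume that $u$ and $v$ are not atoms of $\mu_\alpha$. Let
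\[
r:=v/u,\qquad Q':=\lfloor\sqrt r\,Q\rfloor,\qquad N':=\lfloor\alpha Q'^2\rfloor .
\]
The matrix $A_{N,Q}$ is obtained from $A_{N',Q'}$ by deleting $N'-N$ columns and $|\F_{Q'}|-|\F_Q|$ rows. By Cauchy interlacing, each deletion lowers the number of singular values exceeding $\sqrt{vN}$ by at most one. Hence
\[
N'\mu_{N',Q'}\big((vN/N',\infty)\big)\le N\mu_{N,Q}\big((v,\infty)\big)+(N'-N)+|\F_{Q'}|-|\F_Q| .
\]
Divide by $N$ and let $Q\to\infty$. Since $N'/N\to r$, relation \eqref{weak} gives
\[
r\,\mu_\alpha((u,\infty))\le\mu_\alpha((v,\infty))+(r-1)(1+\rho/\alpha).
\]
As $r>1$, this implies \eqref{Lipschitz}.

\medskip

\noindent\textsc{Proof of \eqref{mass}.} The rank of $A$ is at most $\min\{N,|\F_Q|\}$ and the set $(0,\infty)$ is open. So \eqref{weak} gives the inequality $\le$ in \eqref{mass}.

For the reverse inequality we find a large, well conditioned principal submatrix of $AA^*$. Fix $0<\e<\beta<\min\{\alpha,\rho\}$ and a large number $L_0$. For large $Q$ put $J:=\lfloor Q^2/L_0\rfloor$ and $L:=Q^2/J\in[L_0,2L_0]$. By Lemma \ref{lemCount} and averaging over rotations, $\R/\Z$ can be partitioned into $J$ arcs of equal length so that the numbers $n_1,\dots,n_J$ of points of $\F_Q$ in them satisfy
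\[
\frac1J\sum_{i=1}^J|n_i-\rho L|=O(L^{3/4}\log L).
\]
Keep $\min\{n_i,\lfloor\beta L\rfloor\}$ points from the $i$-th arc, and call the resulting set $\Theta$. Since $\beta<\rho$, we keep at least $\beta L-1-|n_i-\rho L|$ points from that arc. Thus $|\Theta|\ge(\beta-\e)Q^2$, provided that $L_0$ is large enough in terms of $\e$.

The set $Q^2(\Theta+\Z)$ is separated and satisfies \eqref{sparse} with $C=4\beta L_0$. Fix $\alpha'\in(\beta,\alpha)$. By Lemma \ref{lemBeurling} there is $\delta>0$, independent of $Q$, such that for large $Q$
\[
G_{N/Q^2}\big(Q^2(\Theta+\Z)\big)\ge G_{\alpha'}\big(Q^2(\Theta+\Z)\big)\ge\delta I .
\]
Lemma \ref{lemFloquet} turns this into $B_N(\Theta)\ge\delta Q^2I$. By interlacing, $AA^*$ has at least $|\Theta|$ eigenvalues that are at least $\delta Q^2\ge\delta N/\alpha$. Applying \eqref{weak} to a closed half-line, we get
\[
\mu_\alpha([\delta/\alpha,\infty))\ge(\beta-\e)/\alpha .
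\]
Now let $\e\downarrow0$ and $\beta\uparrow\min\{\alpha,\rho\}$. \qed

\section{Copies of Farey sequences. Proof of Theorem \ref{thmEdge}}

We will show that a rescaled copy of any fixed Farey sequence appears, with positive frequency, in all Farey sequences of large order. This forces each finite spectrum into the limiting one. Bounding a finite model by its limit, through copies of it inside larger models, is a device used for random matrices with a variance profile in \cite[Lemma 4.1]{CL}. The coordinates in Lemma \ref{lemPatterns} are the usual ones in the study of Farey statistics, see \cite{BZ}.

\begin{defn}[Frequent pattern]\label{defPattern}
A separated set $P$ is a \emph{frequent pattern} if the following holds for every $\e'>0$ and every $R>0$ with $\pm R\notin P$. There is $c>0$ such that, for all large $Q$, there are at least $cQ^2$ points $\theta_0\in\F_Q$ for which the set
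\[
Q^2(\F_Q+\Z-\theta_0)\cap[-R,R]
\]
is the image of $P\cap[-R,R]$ under a bijection that moves each point by at most $\e'$.
\end{defn}

\begin{lem}\label{lemPatterns}
The following sets are frequent patterns:
\begin{itemize}
\item[(i)] $t^2(\F_m+\Z)$, for every integer $m\ge1$ and every $t\in(m,m+1)$;
\item[(ii)] $\{0,-1,-2,\dots\}$.
\end{itemize}
\end{lem}

\begin{proof}
Take coprime integers $0<q<q'\le Q$, and integers $a,a'$ with $aq'-a'q=1$ and $0<a'\le q'$. Put $\theta_0:=a'/q'$, $x:=q/Q$ and $y:=q'/Q$. The point $\theta_0$ determines the pair $(q,q')$, because $a'q\equiv-1\pmod{q'}$.

The elements of $\F_Q+\Z$ are, each exactly once, the fractions
\[
\theta=\frac{ba+ha'}{bq+hq'}\qquad\text{with } b,h\in\Z,\quad\gcd(b,h)=1,\quad 0<bx+hy\le1 .
\]
For such a fraction,
\begin{equation}\label{position}
Q^2(\theta-\theta_0)=\frac{b}{y(bx+hy)} .
\end{equation}
This number can lie in $[-R,R]$ only if $|b|\le R$. If $h=0$, it equals $1/(xy)$, which exceeds $R$ when $x$ is small. So we consider only $|b|\le R$ and $h\ne0$.

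(i) Restrict $(x,y)$ to the region $0<x<\delta$, $|y-1/t|<\delta$. For small $\delta$, the condition $0<bx+hy\le1$ is then equivalent to $1\le h\le m$. As $\delta\to0$, the number \eqref{position} tends to $t^2b/h$, uniformly in the region.

(ii) Restrict $(x,y)$ to the region $0<x<\delta$, $1-x<y<1$. For small $\delta$, the condition is equivalent to $h=1$ and $b\le0$. As $\delta\to0$, the number \eqref{position} tends uniformly to $b$.

In both cases $\theta_0$ has the required property once $\delta$ is small enough. Each region is a convex polygon, and the number of coprime pairs $(q,q')$ with $(x,y)$ in it is asymptotic to $6Q^2/\pi^2$ times its area.
\end{proof}

\begin{prop}\label{propPattern}
If $P$ is a frequent pattern and $\lambda\in\spec G_\alpha(P)$ is positive, then $\lambda/\alpha\in\supp\mu_\alpha$.
\end{prop}

\begin{proof}
Fix $0<\e<\lambda/5$. Choose a finitely supported unit vector $u\in\ell^2(P)$ with $\|(G_\alpha(P)-\lambda)u\|_2<\e$, say with support in $[-R_0,R_0]$. Let $N:=\lfloor\alpha Q^2\rfloor$ and $B:=Q^{-2}AA^*$. We will choose $R$ large, then $\e'\in(0,1)$ small, and then $Q$ large.

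Take $\theta_0$ as in Definition \ref{defPattern}. For $p\in P\cap[-R,R]$, let $\theta_p\in\F_Q+\Z$ be the point that corresponds to $p$. We identify $\F_Q$ with $(\F_Q+\Z)/\Z$ and call the set of these points the window of $\theta_0$. Define a unit vector $v\in\ell^2(\F_Q)$ by
\[
v(\theta_p):=e\big((N+1)\theta_p/2\big)u(p)
\]
on the window, and $v:=0$ elsewhere.

Since $|D_N(x)|\le1/(2\|x\|)$, for $\theta$ outside the window we have
\[
|(Bv)(\theta)|\le\frac{\|u\|_1}{2(Q^2\|\theta-\theta_0\|-R_0-1)} .
\]
The points of $\F_Q$ are $Q^{-2}$-spaced. So the $\ell^2$ norm of $Bv$ outside the window is at most $\e/2$ if $R$ is large. Inside the window only boundedly many entries of $B$ are involved. By \eqref{Dirichlet} and \eqref{kernelLimit}, the norm of $(B-\lambda)v$ there is at most $3\e/2$ if $\e'$ is small and $Q$ is large. Thus $\|(B-\lambda)v\|_2\le2\e$.

Let $\Pi$ be the spectral projection of $B$ for $[\lambda-4\e,\lambda+4\e]$. The last bound gives $\langle\Pi v,v\rangle\ge3/4$. Each window meets $O(R)$ other windows, so we can select $c'Q^2$ pairwise disjoint ones, with $c'>0$ independent of $Q$. The corresponding vectors are orthonormal, so $\Pi$ has rank at least $3c'Q^2/4$. By \eqref{weak},
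\[
\mu_\alpha\big([(\lambda-5\e)/\alpha,(\lambda+5\e)/\alpha]\big)>0 .
\]
Since $\e$ can be arbitrarily small, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmEdge}]
(a) Fix $N,Q$ as in the statement, and let $\lambda$ be a non-zero eigenvalue of $B_N(\F_Q)$. For all $t>Q$ close enough to $Q$ we have $|N-\alpha t^2|<1$. By Lemma \ref{lemFloquet}, $\lambda/t^2$ lies in the spectrum of $G_\alpha(t^2(\F_Q+\Z))$. Lemma \ref{lemPatterns}(i) and Proposition \ref{propPattern} give $\lambda/(\alpha t^2)\in\supp\mu_\alpha$. Now let $t\downarrow Q$. For \eqref{finiteBound}, take $N=\lfloor\alpha Q^2\rfloor+1$ and use the monotonicity of $\Delta$.

(b) Relation \eqref{weak} gives $\liminf\Delta(N,Q)/Q^2\ge F(\alpha)$. For the upper bound, let $Q':=\max\{Q,\lceil\sqrt{N/\alpha}\,\rceil\}$. Then $Q'\sim Q$, and \eqref{finiteBound} gives $\Delta(N,Q)\le\Delta(N,Q')\le F(\alpha)Q'^2$.

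(c) By (b),
\[
F(\alpha)=\lim_{Q\to\infty}\frac{\Delta(\lfloor\alpha Q^2\rfloor,Q)}{Q^2},\qquad
\frac{F(\alpha)}{\alpha}=\lim_{N\to\infty}\frac{\Delta(N,\lfloor\sqrt{N/\alpha}\rfloor)}{N}.
\]
These formulas give the two monotonicity statements. The upper bound in \eqref{Fbounds} comes from \eqref{LS}. Since $\Delta(N,1)=N$, relation \eqref{finiteBound} with $Q=1$ gives $F(\alpha)\ge\lfloor\alpha\rfloor+1$. It follows that $F(\alpha)/\alpha\ge F(\lceil\alpha\rceil)/\lceil\alpha\rceil\ge1+1/\lceil\alpha\rceil$.

(d) By \eqref{form}, $G_\alpha(\{0,-1,-2,\dots\})$ is a Toeplitz operator with symbol
\[
\xi\mapsto\big|\{j\in\Z:|\xi+j|\le\alpha/2\}\big| .
\]
The essential range of this symbol is $\{\lfloor\alpha\rfloor,\lceil\alpha\rceil\}$. By the theorem of Hartman and Wintner \cite{HW}, the spectrum of a Toeplitz operator with a bounded real symbol is the closed interval between the essential infimum and the essential supremum of the symbol. Apply Lemma \ref{lemPatterns}(ii) and Proposition \ref{propPattern}, and recall that the support is closed.
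\end{proof}

\section{A localization argument and proof of Theorem \ref{thmSharp}}

For $\gamma>0$, let $\mathcal E_\gamma$ be the class of continuous, non-negative, integrable functions $h$ on $\R$ with $\supp\hat h\subset[-\gamma,\gamma]$. By the Fej\'er--Riesz--Akhiezer factorization \cite[Section 7.5]{Boas}, these are exactly the functions $|f|^2$ with $f\in L^2(\R)$ continuous and $\supp\hat f\subset[-\gamma/2,\gamma/2]$. Dualizing \eqref{form}, we get
\begin{equation}\label{dual}
|G_\gamma(S)|_{\op}=\sup\Big\{\sum_{s\in S}h(s):\ h\in\mathcal E_\gamma,\ \int h=1\Big\}.
\end{equation}

Fix $Q\ge2$ and let $S:=Q^2(\F_Q+\Z)$. The plan is as follows. Lemma \ref{lemMV} improves on the bound $\gamma+1$ except along certain long runs of points, which lie next to the fractions with small denominator. On each such run we use Poisson summation instead. A band-limited partition of unity joins the two estimates without any loss.

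Put
\[
m:=k+1,\qquad\eta:=\frac1{32m},\qquad\tau:=\frac{\e}{100},
\]
where $0<\e\le\min\{\eta,1/50\}$ will be chosen small in terms of $m$ only.

An \emph{arm} $\omega$ consists of a reduced fraction $a/q\in\F_Q+\Z$ and a sign $\sigma=\pm1$. We attach to it the number $d=d_\omega:=q/Q$ and the coordinate
\[
t_\omega(z):=\sigma d\,(z-Q^2a/q),\qquad z\in\R .
\]
For a point $s=Q^2a'/q'$ of $S$, with $x:=q'/Q\le1$, we have $t_\omega(s)=\sigma(a'q-aq')/x$. If $0<t_\omega(s)<2$, then necessarily $\sigma(a'q-aq')=1$, and this fixes $q'$ modulo $q$. Therefore
\begin{equation}\label{armPoints}
\begin{gathered}
\text{the points $s\in S$ with $0<t_\omega(s)<2$ satisfy $t_\omega(s)=1/x$,}\\
\text{and their values of $x$ differ by multiples of $d$.}
\end{gathered}
\end{equation}

Call the arm \emph{long} if $d\le\e^2$. For a long arm, define
\[
I_\omega:=\{|t_\omega-1|\le2\eta\},\qquad J_\omega:=S\cap\{|t_\omega-1|\le3\eta\},\qquad Z_\omega:=\{0<t_\omega<2\}.
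\]
The intervals $Z_\omega$ are pairwise disjoint. Indeed, the two arms of one fraction lie on opposite sides of it, while the points of $S$ given by two different fractions are at distance at least $1/(dd')\ge2/d+2/d'$.

Call $s\in S$ \emph{critical} if $1\le t_\omega(s)\le1+\eta$ for some long arm $\omega$. Let $S'$ be the set of non-critical points.

\medskip

\noindent\textsc{Claim 1.} $|G_{k+2\tau}(S')|_{\op}\le m-\tau$.

\smallskip

\noindent\textit{Proof of Claim 1.} We first show that
\begin{equation}\label{Vgain}
V_S(s)\le\frac{\pi^2}3-\frac\e4\qquad\text{for all } s\in S' .
\end{equation}
Write $s=Q^2a_1/q_1$, let $a_2/q_2$ be the next fraction of $\F_Q+\Z$, and put $x_i:=q_i/Q$. Then $a_2q_1-a_1q_2=1$, and the gap to the right of $s$ has length $1/(x_1x_2)$. If this length is at least $1+\e$, then \eqref{Vgain} holds because $1-(1+\e)^{-2}\ge\e$.

Otherwise $1/x_1$ and $1/x_2$ are both less than $1+\e$, so $x_1,x_2\in(1-\e,1]$. Since $Q\ge2$, we have $q_1\ne q_2$. Let $(a,q):=\pm(a_2-a_1,q_2-q_1)$, with the sign that makes $q$ positive. Then $|a_1q-aq_1|=1$. So $a/q$ is reduced, and one of its arms has $t_\omega(s)=1/x_1\in[1,1+\e)$. For this arm $d=|x_1-x_2|<\e$. Also $d>\e^2$, because $s$ is not critical.

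Let $n$ be the number of points of $S$ strictly between $s$ and $Q^2a/q$. By \eqref{armPoints}, $n\le(1-x_1)/d<\e/d$, and so $n+1<2\e/d$. The point $Q^2a/q$ is at distance at least $1/d$ from $s$. Hence the points on this side of $s$ contribute to $V_S(s)$ at most
\[
\sum_{i=1}^n\frac1{i^2}+\sum_{i\ge0}\frac1{(1/d+i)^2}\le\frac{\pi^2}6-\frac1{n+1}+2d\le\frac{\pi^2}6-\frac d{4\e}\le\frac{\pi^2}6-\frac\e4 .
\]
The other side contributes at most $\pi^2/6$, and \eqref{Vgain} follows.

Since $V_{S'}\le V_S$ on $S'$, Lemma \ref{lemMV} gives
\[
|G_{k+2\tau}(S')|_{\op}\le k+2\tau+1-\frac{3\e}{8\pi^2}\le m-\tau .
\]
This proves Claim 1.

\medskip

Next we treat the long arms. By \eqref{armPoints}, each $J_\omega$ is isometric to a subset of a set of the type considered in Lemma \ref{lemArm}. Also $k+2\tau\le m-1/2$. If $\e$ is small enough, that lemma gives
\begin{equation}\label{armBound}
|G_{k+2\tau}(J_\omega)|_{\op}\le m-d_\omega/2\qquad\text{for every long arm }\omega .
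\end{equation}

Fix, independently of all parameters, a Schwartz function $\psi\ge0$ with $\int\psi=1$ and $\supp\hat\psi\subset[-1,1]$. Let $\psi_\tau(z):=\tau\psi(\tau z)$. With $\omega$ running over the long arms, define
\[
\phi_\omega:=\mathbf 1_{I_\omega}*\psi_\tau,\qquad\phi_0:=\mathbf 1_{\R\setminus\bigcup_\omega I_\omega}*\psi_\tau .
\]
These functions are non-negative and their sum is $1$. Their Fourier transforms are supported in $[-\tau,\tau]$.

Let $h\in\mathcal E_{k+\tau}$. Then $\phi_0h$ and all the functions $\phi_\omega h$ belong to $\mathcal E_{k+2\tau}$. Apply Claim 1 to $\phi_0h$ and \eqref{armBound} to $\phi_\omega h$, by means of \eqref{dual}, and add the results. Since $m/(m-y)\ge1+y/m$ for $0\le y<m$, we obtain
\begin{equation}\label{glued}
m\int h\ge\sum_{s\in S}K(s)h(s),
\end{equation}
where
\[
K(s):=\Big(1+\frac\tau m\Big)\phi_0(s)\mathbf 1_{S'}(s)+\sum_\omega\Big(1+\frac{d_\omega}{2m}\Big)\phi_\omega(s)\mathbf 1_{J_\omega}(s).
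\]

\medskip

\noindent\textsc{Claim 2.} If $\e$ is small enough, then $K(s)\ge1$ for all $s\in S$.

\smallskip

\noindent\textit{Proof of Claim 2.} There is $C=C(\psi)$ with $\int_{|z|\ge r}\psi\le Cr^{-4}$ for all $r>0$. So, for small $\e$ and all $0<d\le\e^2$,
\begin{equation}\label{tail}
\int_{|z|\ge\eta/d}\psi_\tau(z)\,dz\le C\Big(\frac{d}{\tau\eta}\Big)^4\le C\Big(\frac{100}\eta\Big)^4\e^2d\le\frac d{4m}.
\end{equation}
Note also that $\tau\ge\e^2/2$. There are three cases.

$\bullet$ The point $s$ is critical, for an arm $\omega$. Then $s\in J_\omega$, and the $\eta/d_\omega$-neighbourhood of $s$ lies in $I_\omega$. By \eqref{tail}, $\phi_\omega(s)\ge1-y$ with $y:=d_\omega/(4m)$.

$\bullet$ The point $s$ is not critical but belongs to some $J_\omega$. Its $\eta/d_\omega$-neighbourhood lies in $Z_\omega$, so it meets no $I_{\omega'}$ with $\omega'\ne\omega$. By \eqref{tail}, $\phi_0(s)+\phi_\omega(s)\ge1-y$ with $y:=d_\omega/(4m)$.

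$\bullet$ The point $s$ belongs to no $J_\omega$. Then $s\in S'$, and $s$ is at distance at least $\eta/\e^2$ from every $I_\omega$. By \eqref{tail}, $\phi_0(s)\ge1-y$ with $y:=\e^2/(4m)$.

In each case $K(s)\ge(1+2y)(1-y)\ge1$. This proves Claim 2.

\medskip

Relations \eqref{dual} and \eqref{glued}, together with Claim 2, give $|G_{k+\tau}(S)|_{\op}\le m$. By Lemma \ref{lemFloquet},
\[
\Delta(\lceil(k+\tau)Q^2\rceil,Q)\le mQ^2\qquad\text{for all } Q\ge2 .
\]
Theorem \ref{thmEdge}(b) then gives $F(k+\tau)\le m$, and \eqref{finiteBound} gives \eqref{sharpLS} with $c_k:=\tau$. The remaining assertions follow from parts (c) and (d) of Theorem \ref{thmEdge}. \qed

\section{Dirichlet characters. Proof of Corollary \ref{corMult}}

Write $\ell^2(\F_Q)=\bigoplus_{q\le Q}\ell^2((\Z/q\Z)^\times)$, and let $\Pi$ be the orthogonal projection onto the span of the primitive characters. By the usual identity for Gauss sums, for primitive $\chi$ modulo $q$,
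\[
q\Big|\sum_nw_n\chi(n)\Big|^2=\Big|\sum_{a\in(\Z/q\Z)^\times}\overline{\chi(a)}\,(Aw)(a/q)\Big|^2 .
\]
So the left side of \eqref{multLS} equals $\|\Pi Aw\|_2^2$, and $\Delta^\times=|A^*\Pi|_{\op}^2\le\Delta$. We have $\Delta\le(k+1+o(1))Q^2$, by Theorems \ref{thmEdge} and \ref{thmSharp} if $\alpha>0$ and by \eqref{LS} if $\alpha=0$. It remains to bound $\Delta^\times$ from below.

We use fractions whose denominators have no small prime factors. Fix $g\ge1$ and an integer $z\ge2$, and let $W:=\prod_{p\le z}p$. Let $L=o(Q)$ be a positive integer and $v\in\C^L$ a unit vector. For a positive integer $b$, put
\[
q_j:=W(b+j)+1,\qquad\theta_j:=\frac{b+j}{q_j},\qquad 1\le j\le L .
\]
These fractions are reduced, and $\theta_i-\theta_j=(i-j)/(q_iq_j)$. Let $b$ range over the $\lfloor\sqrt Q\rfloor$ largest integers for which $q_L\le Q/\sqrt g$. Then $q_j\sim Q/\sqrt g$, uniformly in $j$ and $b$. Define $u\in\ell^2(\F_Q)$ by $u(\theta_j):=e((N+1)\theta_j/2)v_j$, and $u:=0$ elsewhere.

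The proportion of imprimitive characters modulo $q$ is at most $\sum_{p\mid q}1/(p-1)$. Since the $q_j$ are distinct,
\[
\|u-\Pi u\|_2^2\le\sum_j|v_j|^2\sum_{p\mid q_j}\frac1{p-1}.
\]
The average over $b$ of the right side is at most
\[
\sum_{z<p\le Q}\frac1{p-1}\Big(\frac1p+\frac1{\lfloor\sqrt Q\rfloor}\Big)\le\frac1z+o(1).
\]
Choose $b$ for which the right side is at most its average. As $|A|_{\op}=O_k(Q)$, for large $Q$ we get
\begin{equation}\label{multLower}
\sqrt{\Delta^\times}\ge\|A^*u\|_2-O_k(Q/\sqrt z),\qquad\|A^*u\|_2^2=\sum_{i,j}D_N(\theta_i-\theta_j)v_j\overline{v_i}.
\end{equation}

Suppose that $\alpha>0$, and keep $L$ and $v$ fixed. By \eqref{kernelLimit},
\[
Q^{-2}\|A^*u\|_2^2\to\sum_{i,j}\kappa_\alpha(g(i-j))v_j\overline{v_i}.
\]
Let $z\to\infty$ and optimize over $L$ and $v$. By Lemma \ref{lemFloquet},
\[
\liminf\frac{\Delta^\times}{Q^2}\ge|G_\alpha(g\Z)|_{\op}=\frac{\lceil\alpha g\rceil}{g}.
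\]
The right side tends to $k+1$ as $g\downarrow1$.

Suppose that $\alpha=0$, so that $k=0$. Fix $R>0$ and take $g=1$, $L=\lfloor RQ^2/N\rfloor$ and $v_j=L^{-1/2}$. Then $L\to\infty$, and $L=o(Q)$ because $N/Q\to\infty$. Uniformly in $i,j$, we have $D_N(\theta_i-\theta_j)/N=\kappa_1((i-j)N/Q^2)+o(1)$. So the sum in \eqref{multLower} is a Riemann sum, and
\[
\frac{\|A^*u\|_2^2}{Q^2}\to\frac1R\int_0^R\!\!\int_0^R\kappa_1(x-y)\,dx\,dy=\int_{-R/2}^{R/2}\Big(\frac{\sin\pi\xi}{\pi\xi}\Big)^2d\xi .
\]
Letting $z\to\infty$ and $R\to\infty$, we get $\liminf\Delta^\times/Q^2\ge1$. \qed

\section{Two technical lemmas}

The first lemma was used in the proof of Theorem \ref{thmDensity}. It is a simple form of the equidistribution of Farey fractions in almost all short intervals.

\begin{lem}\label{lemCount}
Let $2\le L\le Q^2$, and let $n(x)$ be the number of points of $\F_Q+\Z$ in $(x,x+L/Q^2]$. Then, with an absolute implied constant,
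\[
\int_0^1|n(x)-\rho L|\,dx=O(L^{3/4}\log L).
\]
\end{lem}

\begin{proof}
The lattice
\[
\Lambda_x:=\big\{\big(q\sqrt L/Q,\ (a-qx)Q/\sqrt L\big):a,q\in\Z\big\}
\]
has covolume $1$. The number $n(x)$ counts its primitive points in the triangle $T:=\{(X,Y):0<Y\le X\le\sqrt L\}$, which has area $L/2$. Let $\ell$ be the length of a shortest non-zero vector of $\Lambda_x$, and put $\delta:=L^{-1/4}$.

If $\ell<\delta$, then $\|qx\|<\delta\sqrt L/Q$ for some $1\le q\le\delta Q/\sqrt L$. The set of such $x\in[0,1]$ has measure at most $2\delta^2$. Since always $n(x)\le L+1$, this set contributes $O(\sqrt L)$ to the integral.

Now assume that $\ell\ge\delta$. A convex set $U$ of diameter $D$ contains
\[
\operatorname{area}(U)+O(1+D/\ell)
\]
points of $\Lambda_x$. To see this, count along the lattice lines parallel to a shortest vector. These lines are $1/\ell$ apart, the length of the chord of $U$ is a unimodal function of the line, and $\ell=O(1)$.

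Thus, for an integer $r\ge1$, the triangle $T/r$ contains $L/(2r^2)+O(1+L^{3/4}/r)$ non-zero lattice points. It contains none if $r>\sqrt2\,L^{3/4}$. M\"obius inversion gives $n(x)=L/(2\zeta(2))+O(L^{3/4}\log L)$, and $1/(2\zeta(2))=\rho$.
\end{proof}

The second lemma is the estimate for a single arm that was used in the proof of Theorem \ref{thmSharp}.

\begin{lem}\label{lemArm}
Let $m\ge1$ be an integer, $\eta=1/(32m)$ and $\beta=m-1/2$. There is $d_0=d_0(m)>0$ such that, for all $0<d\le d_0$ and $x_0\in\R$, the set
\[
J:=\Big\{\frac1{xd}:\ x\in(x_0+d\Z)\cap[1-3\eta,1]\Big\}
\]
satisfies $|G_\beta(J)|_{\op}\le m-d/2$.
\end{lem}

\begin{proof}
We may assume that $x_0$ is the largest element of $(x_0+d\Z)\cap[1-3\eta,1]$. Put $s_0:=1/(x_0d)$. Let $h\in\mathcal E_\beta$ with $\int h=1$, and let $\Sigma:=\sum_{s\in J}h(s)$. By \eqref{dual}, we have to show that $\Sigma\le m-d/2$. Note that $|\hat h|\le1$. Also $h(s_0)\le\beta$, by \eqref{dual} applied to a single point.

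Fix a smooth function $\nu:\R\to[0,1]$, depending only on $m$, that equals $1$ on $[1-3\eta,1]$ and is supported in $[1-4\eta,2]$. Let
\[
g(x):=\nu(x)\,x^{-2}\,h\big(1/(xd)\big)\ge0 .
\]
Poisson summation over a progression $m$ times finer than $x_0+d\Z$ gives
\begin{equation}\label{Poisson}
\sum_{x\in x_0+(d/m)\Z}g(x)=\frac md\sum_{l\in\Z}e(lmx_0/d)\,\hat g(lm/d).
\end{equation}
The substitution $z=1/(xd)$ shows that $\hat g(0)\le d\int h=d$. For $l\ne0$,
\[
\hat g(lm/d)=\int_{-\beta}^\beta\hat h(\xi)\int\frac{\nu(x)}{x^2}\,e\big(p(x)/d\big)\,\mathrm dx\,\mathrm d\xi,\qquad p(x):=\frac\xi x-lmx .
\]
On the support of $\nu$ we have $|\xi|/x^2\le\beta/(1-8\eta)\le m-1/4$. Therefore
\[
|p'(x)|\ge|l|m-m+\tfrac14\ge|l|/4 .
\]
The derivatives of $p$ of orders $2$, $3$ and $4$ are $O_m(1)$ there. Three integrations by parts give $\hat g(lm/d)=O_m(d^3/|l|^3)$. So the right side of \eqref{Poisson} is at most $m+O_m(d^2)$.

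On the left side of \eqref{Poisson}, keep only the terms that correspond to points of $J$. For them $\nu(x)=1$ and $x^{-2}\ge1$. If $x\ne x_0$, then even $x^{-2}\ge(1-d)^{-2}\ge1+2d$. Hence
\[
(1+2d)\Sigma\le m+2d\,h(s_0)+O_m(d^2)\le(1+2d)m-d+O_m(d^2).
\]
For small $d$ this gives $\Sigma\le m-d/2$.
\end{proof}

\end{document}
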